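\documentclass[a4paper,12pt]{amsart}

\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathrm{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\cG}{\mathcal{G}}

\title{Random groups do not act on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{random group, circle homeomorphism, orderable group, threshold}

\subjclass[2020]{Primary: 20P05; secondary: 20F05, 20F60, 37E10, 57M60.}


\begin{document}

\begin{abstract}
Let $G$ be a group given by a fixed number $m\ge2$ of generators and $N$ random
relators of length $\ell$. We prove that if $N\ge C\ell$, for a constant $C=C(m)$,
then a.a.s.\ every homomorphism from $G$ to the group of homeomorphisms of the
circle has image of order at most two. In particular, this holds in Gromov's model
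at every positive density. For the binomial triangular model $\Gamma(n,p)$ we prove
that $p=\log n/(24n^2)$ is a sharp threshold for having no nontrivial action on
the circle.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the free group on a set $S$ of $m\ge 2$ generators; the elements of
$S^{\pm}=S\cup S^{-1}$ are called \textit{letters}. We write $G(m,\ell,N)$ for the
group $\langle S|R\rangle$, where $R$ is a list of $N$ independent, uniformly
distributed, cyclically reduced words of length $\ell$. The choice
$N=\lfloor(2m-1)^{d\ell}\rfloor$ gives Gromov's model at \textit{density} $d$
\cite{G}. We also deal with the \textit{triangular model} $\Gamma(n,p)$ of
\cite{ALS}, which has $n$ generators, and in which each cyclically reduced word of
length three is a relator with probability $p$, independently of the others. An event
holds a.a.s.\ if its probability tends to $1$; in the first model $m$ is fixed and
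$\ell\to\infty$, and in the second $n\to\infty$. At densities $d<1/2$, and for
$p\le n^{-3/2-\eps}$, these groups are a.a.s.\ infinite (see \cite{G,Ol,Z}).

Gromov conjectured that a random group has essentially no smooth actions on compact
manifolds (see \cite{F,FS}). We study the one-dimensional version of this problem,
with no smoothness assumed: can a random group act on the circle by homeomorphisms?
Two kinds of partial answers are known. Navas \cite{N} proved that a group with
property (T) can act on the circle by $C^{1+\alpha}$ diffeomorphisms, $\alpha>1/2$,
only through a finite quotient. This applies to random groups at densities $d>1/3$
\cite{Z,KK}, and, by a recent theorem of Oppenheim \cite{Op}, at densities $d>1/4$.
For homeomorphisms, Orlef settled the case of the line. He proved that a.a.s.\ there
is no nontrivial left-orderable quotient at any positive density \cite{Or1}, and that
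the same is true for $\Gamma(n,p)$ when $p\ge(1+\eps)\log n/n^2$ \cite{Or2}. These
results do not decide the case of the circle, since an action on the circle lifts to
the line only after passing to a central extension. To our knowledge, that case was
open at every density $0<d<1/2$.

We answer the question at all positive densities, and with a number of relators which
is only linear in their length. Let $F^+<F$ be the subgroup of words of even length,
and let $G^+$ be its image in $G=G(m,\ell,N)$. If $\ell$ is odd, then $G^+=G$. If
$\ell$ is even, then $G/G^+$ has order two and so acts on the circle. It turns out
that there are no other actions.

\begin{theorem}\label{th:1}
For every $m\ge2$ there is a constant $C$ with the following property. If
$k=k(\ell)\ge1$ and $N\ge C(\ell+k\log k)$, then a.a.s., in every action of
$G=G(m,\ell,N)$ by homeomorphisms on a disjoint union of at most $k$ circles, the
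subgroup $G^+$ acts trivially.

In particular, if $N\ge C\ell$, then a.a.s.\ every homomorphism
$G\to\Homeo(S^1)$ has image of order at most two, and is trivial when $\ell$ is odd.
\end{theorem}

\begin{theorem}\label{th:2}
For every $\eps>0$ there is a constant $C'$ such that if $p\ge C'/n^2$, then a.a.s.\
at least $(1-\eps)n$ of the generators of $\Gamma(n,p)$ lie in the kernel of every
homomorphism $\Gamma(n,p)\to\Homeo(S^1)$.
\end{theorem}

\begin{theorem}\label{th:3}
Let $\omega=\omega(n)\to\infty$. If $p\ge(\log n+\omega)/(24n^2)$, then a.a.s.\ every
homomorphism $\Gamma(n,p)\to\Homeo(S^1)$ is trivial. If
$p\le(\log n-\omega)/(24n^2)$, then a.a.s.\ there is one with infinite image.
\end{theorem}

Homeomorphisms are not required to preserve orientation. Since $\Homeo(\mathbb R)$
embeds in $\Homeo(S^1)$, the theorems cover actions on the line as well. There they
replace the exponential number of relators in \cite{Or1} by a linear one, and the
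constant $1+\eps$ in \cite{Or2} by the optimal constant $1/24$. Consequences for
subgroups of finite index and for actions on surfaces are given in
Corollary~\ref{cor}.

\section{Proof of Theorem \ref{th:1}}

We follow a strategy used by Dahmani, Guirardel and Przytycki \cite{DGP} for trees
and by Orlef \cite{Or1} for the line: each action is replaced by a finite automaton
which certifies that many words act nontrivially, and then one takes a union bound
over the automata. The new point is that, for an action on the circle, an automaton
chosen from a list of size $e^{O(\ell)}$ can do this for most words of length $\ell$.

Let $F$ act on a space $M$ which is a disjoint union of finitely many circles, and let
$x\in M$. A \textit{marking} is a finite set $P\subset M$ which contains $x$ and has at
least two points on each circle. Its \textit{cells} are the points of $P$ and the
components of $M\setminus P$; the latter are called \textit{open cells}. Let $\cG(P,x)$
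be the directed graph whose vertices are the cells, with the base vertex $\{x\}$, and
with an edge labelled $s\in S^\pm$ from $D$ to $D'$ whenever $sD\cap D'\ne\emptyset$.
Reversing an edge labelled $s$ gives an edge labelled $s^{-1}$. The graph
\textit{accepts} a word $w=s_\ell\cdots s_1$ if it contains a closed walk from the
base vertex whose consecutive labels are $s_1,\dots,s_\ell$. If $wx=x$, then $w$ is
accepted, as one sees by following the cells which contain
$x,s_1x,s_2s_1x,\dots$

Theorem \ref{th:1} rests on the following three lemmas.

\begin{lemma}\label{lem:main}
There are absolute constants $K_0$ and $C_0$ such that the following holds for all
$\ell\ge\ell_0(m)$. If $F$ acts on a union of at most $k$ circles, and the orbit of $x$
has at least $K_0$ points, then there is a marking $P$ with $|P|\le C_0\ell+2k$ for
which $\cG(P,x)$ accepts at most a quarter of the reduced words of length $\ell$.
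\end{lemma}

\begin{lemma}\label{lem:count}
Up to isomorphisms preserving the labels and the base vertex, at most
$(k!\,128^K)^m$ graphs $\cG(P,x)$ arise from actions of $F$ on unions of at most $k$
circles and from markings with $|P|\le K$.
\end{lemma}

\begin{lemma}\label{lem:finite}
Let $\ell\ge5$, and let $\varphi$ be a homomorphism from $F$ to any group which is
nontrivial on $F^+$. Then a uniformly random cyclically reduced word $w$ of length
$\ell$ satisfies $\Pr(\varphi(w)=1)\le 1-(2m-1)^{-3}$.
\end{lemma}

We first show how the theorem follows.

\begin{proof}[Proof of Theorem \ref{th:1}]
Put $K=C_0\ell+2k$. Call a graph counted in Lemma~\ref{lem:count} \textit{selective}
if it accepts at most a quarter of the reduced words of length $\ell$. At least $2/3$
of these words are cyclically reduced, because at most one of the $2m-1$ choices of the
last letter is inverse to the first letter. Hence a given selective graph accepts a
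random relator with probability at most $3/8$, and it accepts all $N$ relators with
probability less than $2^{-N}$. If $C$ is large enough, then $(k!\,128^K)^m\le2^{N/2}$.
So a.a.s.\ no selective graph accepts all the relators.

The number of homomorphisms from $F$ to the symmetric group on $K_0$ points does not
depend on $\ell$, while $N\to\infty$. Thus, by Lemma \ref{lem:finite}, a.a.s.\ each of
them which factors through $G$ is trivial on $F^+$.

Suppose that both events hold and that $G$ acts on a union $M$ of at most $k$ circles.
We regard this as an action of $F$. Every relator fixes every $x\in M$, so it is
accepted by every graph $\cG(P,x)$. By Lemma \ref{lem:main} and the first event, all
orbits have fewer than $K_0$ points. By the second event, $G^+$ acts trivially on each
of them.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:count}]
Number and orient the circles so that $x$ lies on the first one. Number the points of
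$P$ on each circle in cyclic order, starting on the first circle from $x$. The numbers
of points on the consecutive circles form a composition of an integer not exceeding
$K$, and there are fewer than $2^K$ such compositions.

For a generator $s\in S$ we record how it permutes the circles (at most $k!$
possibilities), and on which of them it preserves orientation (at most $2^K$
possibilities). Next, consider a circle which contains $a$ points of $P$ and $b$ points
of $sP$. We list the points of $P\cup sP$ on it in cyclic order, starting from its first
point of $P$, and record for each whether it belongs only to $P$, only to $sP$, or to
both (at most $4^{a+b}$ possibilities). We also record the number of the point of $P$
whose image comes first on the list (at most $b\le2^b$ possibilities).

These data determine which cells meet $sD$, for every cell $D$. So they determine all
the edges labelled $s$ or $s^{-1}$. They can be chosen in at most
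$k!\,2^K16^K2^K=k!\,64^K$ ways, and the number of graphs is at most
$2^K(k!\,64^K)^m\le(k!\,128^K)^m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:finite}]
The elements $s^{-1}t$ with $s,t\in S^\pm$ generate $F^+$, so
$\varphi(s)\ne\varphi(t)$ for some letters $s,t$. Write $w=aybz$, where $a,b$ are letters
and $y$ has length three, and condition on $a$, $b$ and $z$. Then $y$ is uniformly
distributed over the at most $(2m-1)^3$ words for which $ayb$ is reduced. There are at
least four letters, so we can choose letters $c\notin\{a^{-1},s^{-1},t^{-1}\}$ and
$c'\notin\{s^{-1},t^{-1},b^{-1}\}$. Both $csc'$ and $ctc'$ are possible values of $y$, and
at most one of them gives $\varphi(w)=1$.
\end{proof}

It remains to prove Lemma \ref{lem:main}. We measure arcs by an approximately stationary
measure, so that a random word does not enlarge them much on average. This use of
stationary measures is familiar in one-dimensional dynamics; see \cite{DKN,DKNP}.

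Fix the action, the point $x$ and $\ell\ge2$. Let $\sigma_i$ be the uniform probability
measure on the reduced words of length $i$. It is invariant under inversion, so for a
measure $\nu$ on $M$ we have $(\sigma_i*\nu)(A)=\E\,\nu(gA)$, where $g$ has law
$\sigma_i$. Put
$$
\theta=1-\frac1\ell,\qquad \mu=\frac1\ell\sum_{i\ge0}\theta^i\,\sigma_i*\delta_x .
$$
Then $\mu$ is a probability measure carried by the countable orbit of $x$; in
particular, it is defined on all subsets of $M$.

\begin{lemma}\label{lem:measure}
The measure $\mu$ has the following properties.
\begin{enumerate}
\item[(a)] $\sigma_t*\mu\le6\mu$ for $0\le t\le\ell$.
\item[(b)] $\frac1\ell\sum_{j=1}^{\ell}\sigma_j*\sigma_j*\delta_x\le24\mu$.
\item[(c)] If the orbit of $x$ has at least $K_0$ points, then for every $y\in M$
$$\mu(\{y\})\le 1/K_0+K_0\sqrt{24m/\ell}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\ge1$ we have
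\begin{equation}\label{eq:rec}
\sigma_1*\sigma_i=\frac{2m-1}{2m}\,\sigma_{i+1}+\frac1{2m}\,\sigma_{i-1}.
\end{equation}
Hence the linear span of the measures $\sigma_i$ is the algebra generated by $\sigma_1$,
and so $\sigma_t*\sigma_i$ is constant on the words of each length. In a product of two
independent random reduced words, exactly $r$ pairs of letters cancel with probability
at most $(2m-1)^{-r}\le3^{-r}$. Therefore
\begin{equation}\label{eq:conv}
\sigma_t*\sigma_i\le\sum_{r=0}^{\min(t,i)}3^{-r}\sigma_{t+i-2r}.
\end{equation}
Note also that $\theta^{-\ell}\le4$.

By \eqref{eq:conv}, the coefficient of $\sigma_h$ in $\sigma_t*\sum_i\theta^i\sigma_i$ is
at most
$$\sum_{r\ge0}3^{-r}\theta^{h-t+2r}\le\tfrac32\,\theta^{h-t}\le6\,\theta^h,$$
which proves (a). Similarly, $\sum_{j=1}^\ell\sigma_j*\sigma_j$ is a combination of the
measures $\sigma_{2h}$ with $h\le\ell$, in which the coefficient of $\sigma_{2h}$ is at
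most $3/2\le24\,\theta^{2h}$. This proves (b).

For (c), observe that \eqref{eq:rec} gives
$\sigma_1*\mu\le\theta^{-1}\mu+\ell^{-1}\sigma_1*\delta_x$. Thus the positive part of
$\sigma_1*\mu-\mu$ has mass at most $3/\ell$, and $\|\sigma_1*\mu-\mu\|_1\le6/\ell$.
Writing $f(y)=\mu(\{y\})\le1$ and summing over the orbit, we get
$$
\sum_y\sum_{s\in S^\pm}\big(f(sy)-f(y)\big)^2
=4m\sum_yf(y)\big(f(y)-(\sigma_1*f)(y)\big)\le\frac{24m}{\ell}.
$$
So $|f(sy)-f(y)|\le\sqrt{24m/\ell}$ for all $y$ and $s$. If $y$ is in the orbit, then at
least $K_0$ points can be reached from it by words of length at most $K_0$. Their total
mass is at most $1$, whence $K_0\big(f(y)-K_0\sqrt{24m/\ell}\big)\le1$.
\end{proof}

For $y\in M$ and $\rho>0$, let $U(y,\rho)$ be the union of all connected sets which
contain $y$ and have $\mu$-measure at most $\rho$. This set is connected (possibly
empty), and
\begin{equation}\label{eq:ball}
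\mu(U(y,\rho))\le2\rho .
\end{equation}
Indeed, $U(y,\rho)$ is the union of the closed arcs which start at $y$ and have measure
at most $\rho$. The arcs going in a given direction are nested, so their union has
measure at most $\rho$.

The next lemma says that, at a suitable time, the random walk started at $x$ is unlikely
to lie in any given arc of small measure.

\begin{lemma}\label{lem:spread}
For every $\eta>0$ there is $j\in\{1,\dots,\ell\}$ such that every connected set
$A\subset M$ with $\mu(A)\le\eta^2$ satisfies $(\sigma_j*\delta_x)(A)\le8\sqrt\eta$.
\end{lemma}

\begin{proof}
By \eqref{eq:ball} and Lemma \ref{lem:measure}(b), we can choose $j$ so that
$$(\sigma_j*\sigma_j*\delta_x)(U(x,\eta))\le48\eta .$$
Let $u,v$ be independent with law $\sigma_j$, and let $A$ be as in the statement. Suppose
that $ux\in A$ and $vx\in A$. Then the connected set $v^{-1}A$ contains both $x$ and
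$v^{-1}ux$. Hence either $\mu(v^{-1}A)>\eta$, or $v^{-1}ux\in U(x,\eta)$. By
Lemma~\ref{lem:measure}(a) we have $\E\,\mu(v^{-1}A)\le6\eta^2$, so the first alternative
has probability at most $6\eta$. The second has probability at most $48\eta$.
Consequently, $(\sigma_j*\delta_x)(A)^2\le54\eta$.
\end{proof}

Given a marking $P$ and a word $u=s_t\cdots s_1$, let $I(u)$ be the union of the cells at
which a walk in $\cG(P,x)$ can end, if it starts at the base vertex and has labels
$s_1,\dots,s_t$. Below we use twice the following simple fact. If a uniformly random
reduced word is cut at a fixed place and one of the two parts is given, then the
conditional law of the other part, of length $i$ say, is at most
$\frac{2m}{2m-1}\sigma_i\le\frac43\sigma_i$.

\begin{lemma}\label{lem:error}
The set $I(u)$ is connected and contains $ux$. Moreover, suppose that every point has
$\mu$-measure at most $\beta$ and every open cell has $\mu$-measure at most $\kappa$. If
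$u$ has law $\sigma_t$ with $t\le\ell$, then
$$\E\,\mu(I(u))\le\beta+16\ell\kappa .$$
\end{lemma}

\begin{proof}
Let $I_i=I(s_i\cdots s_1)$. Then $I_0=\{x\}$, and $I_i$ is the union of the cells which
meet $s_iI_{i-1}$. The first assertion follows by induction.

A cell which meets $s_iI_{i-1}$, but is not contained in it, is an open cell containing a
boundary point of $s_iI_{i-1}$. A connected subset of a circle has at most two boundary
points. Thus $I_i\subset s_iI_{i-1}\cup D_i$, where $D_i$ is a union of at most two open
cells and depends only on $s_1,\dots,s_i$. It follows that
$$
I(u)\subset\{ux\}\cup\bigcup_{i=1}^t s_t\cdots s_{i+1}D_i .
$$
Conditioning on $s_1,\dots,s_i$ and using Lemma \ref{lem:measure}(a), we obtain
$$
\E\,\mu(s_t\cdots s_{i+1}D_i)\le\tfrac43\,\E\,(\sigma_{t-i}*\mu)(D_i)
\le\tfrac43\cdot6\cdot2\kappa=16\kappa .
$$
Summing over $i$ gives the required bound.
\end{proof}

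\begin{proof}[Proof of Lemma \ref{lem:main}]
Set
$$
\eta=10^{-4},\qquad \beta=\frac{\eta^2}{200},\qquad
\kappa=\frac{\eta^2}{3200\,\ell},\qquad K_0=\frac2\beta,\qquad C_0=\frac{3200}{\eta^2}.
$$
By Lemma \ref{lem:measure}(c), if $\ell$ is large in terms of $m$, then every point has
measure at most $\beta$.

To define $P$, mark two points on each circle, with $x$ among the marked points.
Identify each circle with $[0,1)$ so that $0$ is marked. For every integer $i\ge1$ such
that $i\kappa$ is smaller than the measure of this circle, mark also the least $t$ with
$\mu([0,t])\ge i\kappa$. Then every open cell has measure at most $\kappa$, and
$|P|\le2k+1/\kappa=C_0\ell+2k$.

Take $j$ from Lemma \ref{lem:spread}. Write a uniformly random reduced word of length
$\ell$ as $w=v^{-1}u$, where $u$ has length $j$. Then $u$ and $v$ have laws $\sigma_j$ and
$\sigma_{\ell-j}$. By Lemma \ref{lem:error}, each of $\mu(I(u))$ and $\mu(I(v))$ has
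expectation at most $\eta^2/100$. So, outside an event of probability at most $0.08$,
\begin{equation}\label{eq:small}
\mu(I(u))\le\eta^2/4\qquad\text{and}\qquad\mu(I(v))\le\eta^2/4 .
\end{equation}

Suppose that \eqref{eq:small} holds and that $w$ is accepted. Consider the cell reached
after $j$ steps of an accepting walk. It is contained in $I(u)$, and, as we see by
reversing the rest of the walk, also in $I(v)$. Hence $I(u)\cup I(v)$ is a connected set
of measure at most $\eta^2/2$ which contains $ux$ and $vx$, and therefore
$$ux\in U(vx,\eta^2/2).$$
The set on the right depends only on $v$, is connected, and by \eqref{eq:ball} has
measure at most $\eta^2$. Conditioning on $v$ and applying Lemma \ref{lem:spread}, we see
that this event has probability at most $\frac43\cdot8\sqrt\eta<0.11$. Altogether, $w$ is
accepted with probability less than $0.19$.
\end{proof}

We close the section with two consequences of Theorem \ref{th:1}.

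\begin{corollary}\label{cor}
Let $G$ be a random group at density $d>0$, and let
$k=\lfloor(2m-1)^{d\ell}/\ell^2\rfloor$. Then a.a.s.\ the following hold.
\begin{enumerate}
\item[(i)] Every subgroup of $G$ of index at most $k$ contains $G^+$, and every
homomorphism $G^+\to\Homeo(S^1)$ is trivial.
\item[(ii)] Let $G$ act by $C^1$ diffeomorphisms on a connected surface $\Sigma$. If some
orbit has at most $k$ points, or if $\partial\Sigma$ is a nonempty union of at most $k$
circles, then $G^+$ acts trivially.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{th:1} applies with this $k$. An action of a subgroup $H$ of index at most $k$
on the circle induces an action of $G$ on $G\times_HS^1$, which is a union of at most $k$
circles. Since $G^+$ acts trivially there, it is contained in $H$ and acts trivially on
the original circle. This gives (i). In particular, every homomorphism
$G^+\to\mathbb R$ is trivial.

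In both cases of (ii) the group $G^+$ fixes a point of $\Sigma$, by (i) or by
Theorem~\ref{th:1}. Let $z$ be any such point. By (i), $G^+$ acts trivially on the circle
of rays in the tangent plane at $z$. So it acts on this plane by positive scalars, and
hence trivially. Now we use Thurston's stability argument \cite{T}. Suppose that there
are points $z_i\to z$ which are not fixed by $G^+$. Working in a chart, let $\rho_i>0$ be
the maximum of $|gz_i-z_i|$ over a finite generating set of $G^+$. Since all derivatives
at $z$ are the identity, along a subsequence the maps $g\mapsto(gz_i-z_i)/\rho_i$ converge
to a nonzero homomorphism $G^+\to\mathbb R^2$, which is impossible. Thus the fixed set of
$G^+$ is open. It is also closed and nonempty, so it equals $\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{th:2}}\label{sec3}

From now on $\langle S|R\rangle$ is a triangular presentation with $|S|=n$. For
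$0<\alpha\le1/5$ we call it \textit{$\alpha$-full} if, for any sets $A,B,C\subset S^\pm$
with at least $\alpha n$ letters each, there is a relator $abc\in R$ with $a\in A$,
$b\in B$ and $c\in C$.

\begin{lemma}\label{lem:full}
If $p\ge5\alpha^{-3}/n^2$, then a.a.s.\ the presentation of $\Gamma(n,p)$ is
$\alpha$-full.
\end{lemma}

\begin{proof}
There are at most $64^n$ triples $(A,B,C)$, and each of them gives at least
$(\alpha n-2)^3$ cyclically reduced words $abc$. Since $\log 64<5$, the probability that
some triple gives no relator is at most $64^n\exp(-p(\alpha n-2)^3)\to0$.
\end{proof}

\begin{lemma}\label{lem:movers}
Suppose that a group with an $\alpha$-full presentation acts on the circle. Then every
point is moved by fewer than $\alpha n$ letters.
\end{lemma}

\begin{proof}
Fix a point $x$. For every relator $abc$ we have
\begin{equation}\label{eq:rel}
b(cx)=a^{-1}x .
\end{equation}
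For a point $y$ let $L_y=\{s\in S^\pm: sx=y\}$.

We first show that $|L_y|\ge\alpha n$ for some $y$. Suppose not. Going around the circle,
we can then find three disjoint closed arcs $J_1,J_2,J_3$, each of which contains $sx$ for
at least $\alpha n$ and at most $2\alpha n$ letters $s$. A connected set which meets all
three arcs contains at least two of the three gaps between them, so two such sets cannot
be disjoint. Hence for every letter $b$ there are $i\in\{1,2\}$ and $j\in\{1,2,3\}$ with
$bJ_i\cap J_j=\emptyset$. One pair $(i,j)$ works for a set $B$ of at least $n/3$ letters.
By fullness there is a relator $abc$ with $a^{-1}x\in J_j$, $b\in B$ and $cx\in J_i$. This
contradicts \eqref{eq:rel}.

So let $|L_y|\ge\alpha n$. There is a relator $abc$ with $a,b\in L_y^{-1}$ and $c\in L_y$,
and for it \eqref{eq:rel} reads $x=y$. Thus at least $\alpha n$ letters fix $x$. If at
least $\alpha n$ letters moved $x$, there would be a relator $abc$ in which $a$ and $c$ fix
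$x$ but $b$ does not, again contradicting \eqref{eq:rel}.
\end{proof}

Call a set $T\subset S$ \textit{closed} if no relator has exactly one of its three letters
in $T\cup T^{-1}$. A union of closed sets is closed. In any action, the set $T_x$ of
generators which move a given point $x$ is closed.

\begin{proof}[Proof of Theorem \ref{th:2}]
Let $\alpha=\min(\eps,1/5)$ and $C'=5\alpha^{-3}$. By Lemma \ref{lem:full} we may assume
that the presentation is $\alpha$-full. Call $T\subset S$ \textit{small} if
$|T|<\alpha n/2$.

Let $T$ be the union of two small closed sets. It is closed, and more than $\alpha n$
letters lie outside $T\cup T^{-1}$. If $T$ were not small, fullness would give a relator
with exactly one letter in $T\cup T^{-1}$. So $T$ is small. It follows that the union $T^*$
of all small closed sets is small, and this set depends only on the presentation. By
Lemma \ref{lem:movers}, we have $T_x\subset T^*$ for every action on the circle and every
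point $x$. Hence all generators outside $T^*$ act trivially in every action.
\end{proof}

\section{Proof of Theorem \ref{th:3}}

In view of Section \ref{sec3}, it is enough to determine when the last small closed set
disappears.

\begin{lemma}\label{lem:closed}
If $p\ge(\log n+\omega)/(24n^2)$, then a.a.s.\ there is no closed set $T$ with
$1\le|T|\le n/10$.
\end{lemma}

\begin{proof}
If $|T|=t\ge1$, then the number of cyclically reduced words of length three with exactly
one letter in $T\cup T^{-1}$ is
$$3\cdot2t\,(2n-2t)(2n-2t-1)\ge24tn^2(1-4t/n).$$
So, for $t\le n/10$, the expected number of closed sets of size $t$ is at most
$$
\Big(\frac{en}{t}\Big)^t\exp\big(-t(\log n+\omega)(1-4t/n)\big)
\le\Big(e^{1-\omega/2}\,\frac{n^{4t/n}}{t}\Big)^t .
$$
The logarithm of $n^{4t/n}/t$ is a convex function of $t$. Checking the endpoints, we see
that $n^{4t/n}/t\le2$ on $[1,n/10]$ when $n$ is large. The sum of the expectations is
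therefore at most $\sum_{t\ge1}(2e^{1-\omega/2})^t$, which tends to $0$.
\end{proof}

The opposite bound comes from generators which occur in no relator. The argument is the
second moment computation from \cite{ALS}, carried out up to the threshold.

\begin{lemma}\label{lem:unused}
If $p\le(\log n-\omega)/(24n^2)$, then a.a.s.\ some generator occurs in no relator.
\end{lemma}

\begin{proof}
On $n$ generators there are $W_n=(2n-1)^3+1$ cyclically reduced words of length three.
A given generator, or its inverse, occurs in $h=W_n-W_{n-1}\le24n^2$ of them, and at least
one of two given generators occurs in $W_n-W_{n-2}=2h-O(n)$ of them. Let $X$ be the number
of generators which occur in no relator. Then
$$\E X=n(1-p)^h\ge e^{\omega-o(1)}\to\infty$$
and
$$\E X(X-1)\le(\E X)^2(1-p)^{-O(n)}=(1+o(1))(\E X)^2 .$$
By Chebyshev's inequality, a.a.s.\ $X>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
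Let $p\ge(\log n+\omega)/(24n^2)$. By Lemmas \ref{lem:full} and \ref{lem:movers} with
$\alpha=1/5$, a.a.s.\ for every action on the circle and every point $x$ the closed set
$T_x$ has fewer than $n/10$ elements. By Lemma \ref{lem:closed} it is empty, so the action
is trivial.

If $p\le(\log n-\omega)/(24n^2)$, then by Lemma \ref{lem:unused} a.a.s.\ $\Gamma(n,p)$ maps
onto $\mathbb Z$, which acts faithfully on both the circle and the line.
\end{proof}

Finally, Antoniuk, \L uczak and \'Swi\c atkowski \cite{ALS} proved that a.a.s.\ all
generators of $\Gamma(n,p)$ are nontrivial when $p=n^{3(d-1)+o(1)}$ with $d<4/9$. Combining
this with Theorem \ref{th:2} for $p\le\log n/n^2$, and using Theorem \ref{th:3} for larger
$p$, we find an absolute constant $C'$ such that a.a.s.\ $\Gamma(n,p)$ does not embed in
$\Homeo(S^1)$ whenever $C'/n^2\le p\le n^{-3/2-\eps}$. For orientation-preserving actions on
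the line this was shown by Orlef \cite{Or2}.

\end{document}
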